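\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Cst}{\mathsf{Cst}}
\newcommand{\I}{\mathcal I}
\newcommand{\En}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}

\title[N\'eel order in valence-bond solids]{N\'eel Order in Valence-Bond Solids and Symmetry Breaking for General $O(N)$ Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the valence-bond state of Affleck, Kennedy, Lieb and Tasaki has N\'eel order in dimension $d\ge3$ when the number of bonds per edge is large, as has been expected since 1988. More generally, classical $O(N)$ spins have long-range order at low temperature for every nearest-neighbour interaction with a unique, nondegenerate ferromagnetic minimum. No positivity of Fourier coefficients is assumed. The proof carries over to the sphere the protected estimates and the induction on scales that Disertori, Sabot and Tarr\`es \cite{dst}, following Disertori, Spencer and Zirnbauer \cite{dsz}, used for reinforced random walk. Supersymmetry is replaced by a convexity estimate in which sparse non-convex defects are integrated out scale by scale.
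\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting and main result.}
Let $\T=(\Z/L\Z)^d$ with $L$ even, and let $M\ge1$ be an integer. Attach two boson modes $a_x,b_x$ to each vertex. The valence-bond solid of multiplicity $M$ is the vector
$$\prod_{x\sim y}(a_x^\dagger b_y^\dagger-b_x^\dagger a_y^\dagger)^M|0\rangle ,$$
with one factor for each edge. It describes quantum spins $\mathbf S_x$ of length $S=dM$, and is an exact ground state of an isotropic nearest-neighbour antiferromagnet. Write $\omega_M$ for the expectation in the normalised vector.

These states were introduced by Affleck, Kennedy, Lieb and Tasaki \cite{aklt}, who found N\'eel order on Cayley trees of large degree. On the hexagonal lattice with $M=1$ the state is disordered \cite{klt}. Arovas, Auerbach and Haldane \cite{aah} observed that $1/M$ acts as a classical temperature, so that order is expected for $d\ge3$ and large $M$. Simulations support this \cite{psa}. To our knowledge it has not been proved on any Euclidean lattice.

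\begin{theorem}\label{thm:neel}
Let $d\ge3$. There are constants $M_c(d)$ and $\Cst(d)$ such that, if $M\ge M_c(d)$ and $L$ is a sufficiently large power of $2$, then for all $x\ne y$ in $\T$,
$$(-1)^{\sum_i(x_i-y_i)}\,\omega_M(\mathbf S_x\cdot\mathbf S_y)\ge(S+1)^2\bigl(1-\Cst(d)M^{-1/16}\bigr).$$
\end{theorem}

We deduce this from a result on classical spins $s_x\in\mathbb S^{N-1}$. Let $U:[-1,1]\to[0,\infty]$ be a Borel function such that
\begin{equation}\label{U}
U(1)=0,\quad U\text{ is $C^2$ near }1,\quad U'(1)<0,\quad \inf_{t\le1-\varepsilon}U(t)>0\ \text{ for all }\varepsilon>0 .
\end{equation}
Let $\langle\cdot\rangle$ be the expectation for the probability measure
\begin{equation}\label{gibbs}
\frac1Z\prod_{x\sim y}e^{-\beta U(s_x\cdot s_y)}\prod_{x\in\T}ds_x ,
\end{equation}
where $ds$ is the uniform probability on the sphere.

\begin{theorem}\label{thm:fluct}
Let $d\ge3$, $N\ge3$, and assume \eqref{U}. If $\beta\ge\beta_c(d,N,U)$ and $L$ is a sufficiently large power of $2$, then for all $x,y\in\T$,
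$$\langle|s_x-s_y|^2\rangle\le\Cst(d,N,U)\,\beta^{-1/16}.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:neel}]
The coherent-state representation \cite{aah,klt} states that, for $x\ne y$, $\omega_M(\mathbf S_x\cdot\mathbf S_y)$ is $(S+1)^2$ times the mean of $\Omega_x\cdot\Omega_y$ under the density proportional to $\prod_{u\sim v}((1-\Omega_u\cdot\Omega_v)/2)^M$ on $(\mathbb S^2)^\T$. Reverse the spins of the odd sublattice. This gives \eqref{gibbs} with $N=3$, $\beta=M$ and $U(t)=-\log((1+t)/2)$, which satisfies \eqref{U}.
\end{proof}

\begin{remark}
The constant $M_c(d)$ is very large. We do not reach $M=1$, which is also expected to be ordered on $\Z^3$ \cite{psa}.
\end{remark}

For $U(t)=1-t$, long-range order is the theorem of Fr\"ohlich, Simon and Spencer \cite{fss}. Their infrared bound uses an edge weight which is a Gaussian times a positive definite kernel. Such a product has infinite rank, so the polynomial weight of the valence-bond solid is excluded. Han \cite{han} recently obtained an infrared bound for Villain-type interactions. Among other methods, Balaban's renormalisation group \cite{bal} treats the $N$-vector model with quadratic gradient energy. The arguments of \cite{fs,gs} apply to abelian models or on the Nishimori line, and Garban and de Montgolfier \cite{gm} treat the easy-plane Heisenberg model. In Theorem \ref{thm:fluct} the interaction is isotropic, and away from its minimum it may be non-monotone, discontinuous or infinite.

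Our starting point is the work of Disertori, Sabot and Tarr\`es \cite{dst}. They show that the method of \cite{dsz} survives when the exponential edge weight of the hyperbolic sigma model is replaced by a power $B_e^{-a}$ of the inner product. The valence-bond weight is a compact analogue of that power. In their method, fluctuations along one direction of symmetry are bounded by an effective resistance, in a network determined by the other coordinates. This bound is \emph{protected} by an event of alignment at smaller scales, which keeps the resistance small. An induction on scales then removes the protection.

We follow this scheme, with rotations in a plane as the direction of symmetry. The supersymmetric Ward identities of \cite{dsz,dst} are not available on the sphere. In their place we use the chessboard estimate \cite{fils} for reflections through vertices, which holds for every $U$, and a new convexity statement, Proposition \ref{prop:convex}.

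Conditioning on all but one angle is a classical device; see Aru, Garban and Sep\'ulveda \cite{ags}, who also show that the geometry of the weak edges matters. Gaining convexity by integrating out variables is an idea of Cotar, Deuschel and M\"uller \cite{cdm,cd}, and non-convex gradient models at low temperature were treated by renormalisation in \cite{akm}. The coupling in Lemma \ref{lem:lip} is that of Funaki and Spohn \cite{fsp}.

\medskip\noindent{\bf Notation and conventions.}
Lattice distances are taken in the supremum norm, and $\Delta(z,\rho)$ is the ball of centre $z$ and radius $\rho$. Other norms are Euclidean. A $1$-form (resp.\ $2$-form) is an antisymmetric function of oriented edges (resp.\ plaquettes), and $\mathrm d$ is the exterior derivative. For $e=(x,y)$ we put $\nabla_e\varphi=\varphi_y-\varphi_x$. The positive constants $\Cst$ and $c$ depend only on $d,N,U$, and $\Cst(d)$ depends only on $d$. Throughout, $\beta$ is assumed large in terms of $d,N,U$.

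\subsection{Organization of the paper}
Section \ref{sec:intro} defines the auxiliary variables and the good cubes, and states the two main estimates. Section \ref{sec:good} shows that spins are aligned in good cubes. Section \ref{sec:ind} carries out the induction and proves Theorem \ref{thm:fluct}. The protected estimate is proved in Section \ref{sec:prot}, and the convexity estimate in Section \ref{sec:conv}.

\section{Introduction to the proof}\label{sec:intro}
\subsection{Planes and auxiliary edge variables}\label{sec:aux}
Fix $r_0\le1/10$ such that $U$ is $C^2$, with $U'\le U'(1)/2$, on $[1-33r_0^2,1]$. Let $\delta=r_0/10$, and let $\mathcal V$ be a finite $\delta$-net of the sphere. We identify an oriented plane $P\subset\R^N$ with $\mathbb C$, and write $P$ also for the orthogonal projection onto it.

For $v\in\mathcal V$, the planes with $2r_0<|Pv|<3r_0$ form a nonempty open set, so their area forms span all alternating bilinear forms. Hence there are a finite set $\mathcal P_v$ of such planes and a constant $\kappa>0$ with
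\begin{equation}\label{wedge}
\max_{P\in\mathcal P_v}\bigl|\operatorname{Im}(\overline{Pm}\,Pm')\bigr|\ge\kappa\,|m\wedge m'|\qquad(m,m'\in\R^N).
\end{equation}
Let $\mathcal P=\bigcup_v\mathcal P_v$.

Given $P\in\mathcal P$, write $s_x=(r_xe^{i\theta_x},s_x^\perp)$. For $e=(x,y)$ we have
$$s_x\cdot s_y=a_e+b_e\cos\nabla_e\theta,\qquad a_e=s_x^\perp\cdot s_y^\perp,\quad b_e=r_xr_y .$$
Call $e$ \emph{tame} if $r_x,r_y\in[r_0,4r_0]$ and $a_e+b_e\ge1-r_0^2$. For tame edges the function $t\mapsto U(a_e+b_e\cos t)$ is $C^2$. Its second derivative is bounded in modulus by $\Cst$, and is at least $c$ on a fixed interval $[-2t_0,2t_0]$, with $0<t_0<1$. We may therefore fix an even convex $C^2$ function $\Psi$, which vanishes on $[-t_0,t_0]$ and satisfies $\Psi(t)\ge ct^2$ for $|t|\ge\pi$, such that
\begin{equation}\label{V}
V_e(t)=\beta\bigl(U(a_e+b_e\cos t)+\Psi(t)\bigr)\quad\text{satisfies}\quad\lambda_-\beta\le V_e''\le\lambda_+\beta\ \text{ on }\R
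\end{equation}
for all tame edges. Here $0<\lambda_-\le1\le\lambda_+$ depend only on $U$. Note that
$$Z_\Psi:=\sup_t\sum_{m\in\Z}e^{-\beta\Psi(t+2\pi m)}\in[1,1+e^{-c\beta}].$$

Conditionally on the spins, and independently for each plane $P\in\mathcal P$ and each edge $e$, we sample a mark and a real number $\eta_e=\eta_e^P$. Let $t\in(-\pi,\pi]$ represent $\nabla_e\theta$. If $e$ is tame then, for each $m\in\Z$, with probability $e^{-\beta\Psi(t+2\pi m)}/Z_\Psi$ we leave $e$ unmarked and set $\eta_e=t+2\pi m$. In all remaining cases $e$ is \emph{marked} and $\eta_e=t$. We regard $\eta$ as a $1$-form, and denote by $\Pb$ the joint law of all these variables.

Fix $P$, and condition on $(r_x,s_x^\perp)_x$ and on the set of marked edges. Then $(\theta,\eta)$ has density proportional to
\begin{equation}\label{cond}
\prod_e w_e(\eta_e)
\end{equation}
with respect to the uniform measure on $\theta$ and the counting measure on $\{\eta\equiv\nabla\theta\bmod2\pi\}$. If $e$ is unmarked then $w_e=e^{-V_e}$. If $e$ is marked then $w_e$ is \emph{singular}, by which we mean nonnegative, bounded, even, and zero outside $[-\pi,\pi]$.

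\subsection{Scales and good cubes}
Let $\alpha\in(0,1)$ be the constant of Lemma \ref{lem:lip} below, which depends only on $d$ and $\lambda_\pm$. Set
$$A_1=1+\lceil(8d+22)/\alpha\rceil,\qquad A_2=dA_1+d+6,\qquad A=100d(A_2+1),$$
$$n=7A^2,\qquad n'=n(2n+1)^d .$$
Let $L_0$ be the largest power of $2$ not exceeding $\beta^{1/8}$. Thus $L_0$ is large compared with all these constants. Assume $L/4\ge L_0^A$, and let $K$ be maximal with $L_0^{A^K}\le L/4$. Put $L_k=L_0^{A^k}$ for $k<K$, and $L_K=L/4$. Then
$$L_k^A\le L_{k+1}\le L_k^{A^2}.$$

For a power $\ell$ of $2$, a \emph{cube of side $\ell$} is a closed cube $\ell z+[0,\ell]^d$, $z\in\Z^d$. Two cubes of the same side are \emph{adjacent} if they share a face. A \emph{$k$-cube} is a cube of side $L_k$, and its \emph{children} are the $(k-1)$-cubes it contains.

For a cube of side $1$, let $m_B$ be the mean of the spins at its corners. For a larger cube $B$, let $m_B$ be the average over the unit cubes in $B$. We put $u_B=m_B/|m_B|$.

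An edge $(x,y)$ is \emph{steep} if $|s_x-s_y|>L_0^{-2}$. It is \emph{rough} if it is steep or if, for some $P\in\mathcal P$, it is tame and is either marked or has $|\eta_e^P|>\pi$.

\begin{definition}\label{def:good}
A $0$-cube is \emph{good} if it has no rough edge, and all its vertices are then \emph{regular}. A $k$-cube which is not good is \emph{bad}. Suppose good $k$-cubes and their regular vertices are defined, and let $L_k\le\ell<L_{k+1}$.

A cube of side $\ell$ is \emph{clean} if all its $k$-cubes are good; its regular vertices are theirs. A pair of adjacent cubes $B,B'$ of side $\ell$ is \emph{twisted} if both are clean, the spins at their regular vertices are all within $\delta$ of one unit vector, and
$$|m_B\wedge m_{B'}|>\ell^{-1/4}.$$

A $(k+1)$-cube is \emph{good} if none of the following occurs:
\begin{itemize}
\item[(a)] more than $n$ of its children are bad;
\item[(b)] one of its edges has $|\eta^P_e|>L_k$ for some $P\in\mathcal P$;
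\item[(c)] it contains a twisted pair of some side $\ell\in[L_k,L_{k+1})$.
\end{itemize}
A child of a good cube is \emph{lost} if its centre is within $nL_k$ of the centre of a bad child, and \emph{kept} otherwise. The regular vertices of a good cube are those of its kept children.
\end{definition}
A good cube has at most $n'$ lost children, and its kept children are good.

\subsection{Estimate on the effective stiffness}
Marked edges and vortices will be confined to sets of the following kind.

\begin{definition}\label{def:core}
A \emph{system of cores of depth $k$} is a family of sets $D\subset\T$. Each has a level $j\in\{0,\dots,k-1\}$, a centre $z$ and a radius $\rho\in[L_j^{A_2},L_j^{A_2+1}/100]$, and
\begin{itemize}
\item[(i)] $D\subset\Delta(z,2\rho)$ and $|D|\le L_j^{d+1}$;
\item[(ii)] $\Delta(z,19\rho)$ meets no other core of level $\ge j$;
\item[(iii)] the balls $\Delta(z,19\rho)$ of distinct cores of the same level are disjoint.
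\end{itemize}
\end{definition}

Suppose every edge carries an even $C^2$ function $V_e$ with $\lambda_-\beta\le V_e''\le\lambda_+\beta$. Suppose also that every core $D$, of level $j$, carries a weight
\begin{equation}\label{W}
W_D(\varphi)=\sum_{\nu\in\mathcal N_D}\ \prod_{e\subset D}w_e(\nabla_e\varphi+2\pi\nu_e)\,e^{V_e(\nabla_e\varphi)},
\end{equation}
which is not almost everywhere zero. Here $\mathcal N_D=-\mathcal N_D$ is a set of integer $1$-forms on the edges of $D$, bounded by $L_j^{d+3}$, and each $w_e$ is singular or equal to $e^{-V_e}$.

A \emph{cell} is a set $C$ of edges. Its interior $C^\circ$ is the set of vertices all of whose edges lie in $C$. The other endpoints of its edges form $\partial C$. For $\psi\in\R^{\partial C}$ put
\begin{gather*}
Q_C(\psi)=\min\Bigl\{\sum_{e\in C}(\nabla_e\varphi)^2:\ \varphi=\psi\text{ on }\partial C\Bigr\},\\
e^{-F_C(\psi)}=\int\prod_{e\in C}e^{-V_e(\nabla_e\varphi)}\prod_{D\subset C^\circ}W_D(\varphi)\prod_{x\in C^\circ}d\varphi_x,\qquad\varphi=\psi\text{ on }\partial C.
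\end{gather*}
The function $F_C$ is even and invariant under the addition of constants.

\begin{proposition}\label{prop:convex}
For every system of cores of depth $k\le K$, the edges can be partitioned into cells of diameter at most $L_k^{1/(100d)}$, which are single edges if $k=0$, with the following properties. Each core lies in the interior of a cell. Each $F_C$ is $C^2$, and $F_C''\ge\frac12\lambda_-\beta\,Q_C$ as quadratic forms.
\end{proposition}
Thus, after the interiors are integrated out, the field is at least as stiff as a Gaussian network with conductances $\lambda_-\beta/2$.

\subsection{Protected estimate}
A family of events $(\mathcal A_i)$ is called \emph{$p$-rare} if $\Pb(\bigcap_{i\in J}\mathcal A_i)\le p^{|J|}$ for every set $J$ of indices.

The measure $\Pb$ is reflection positive for coordinate hyperplanes through vertices. Indeed, given the variables on the vertices and edges fixed by the reflection, the two halves are independent and have mirror-image laws. We can therefore use the chessboard estimate \cite{fils}, \cite[Section 5]{bis}, in the following form.

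Tile $\T$ by $T$ translates of a closed box, with an even number in each direction. For an event $\mathcal A$ depending on the variables in one box, let $\mathcal A_t$ be its image in box $t$ under successive reflections, and put
$$\mathfrak z(\mathcal A)=\Pb\Bigl(\bigcap_t\mathcal A_t\Bigr)^{1/T}.$$
Then $(\mathcal A_t)$ is $\mathfrak z(\mathcal A)$-rare, and $\mathfrak z(\mathcal A\cup\mathcal A')\le\mathfrak z(\mathcal A)+\mathfrak z(\mathcal A')$.

The pairs of adjacent cubes of a given side $\ell\le L/8$ split into $2d$ such tilings. The event that a pair is twisted depends only on the variables in the pair, and its reflection is the same event for the reflected pair.

\begin{proposition}\label{prop:prot}
Let $k<K$ and $L_k\le\ell<L_{k+1}$. In each of these tilings, the events that the pairs are twisted form an $\exp(-\ell^{1/8})$-rare family.
\end{proposition}
The first two conditions in the definition of a twisted pair are the protection. They play the role of the indicators $\overline\chi_{xy}$ in \cite{dst}.

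\section{Estimates on good cubes}\label{sec:good}
This section is deterministic.

\begin{lemma}\label{lem:align}
If $x$ is a regular vertex of a good $k$-cube $B$, then $|s_x-u_B|\le\Cst\,L_0^{-1/4}$.
\end{lemma}
\begin{proof}
We begin with two observations. First, adjacent good $k$-cubes have a common regular vertex. Indeed $(L_k/L_{k-1})^{d-1}>2n'$, so they have adjacent kept children, and we conclude by induction.

Second, in a good or clean cube, the proportion of unit cubes with a non-regular corner is at most $\sum_jn'(L_j/L_{j+1})^d\le1/10$. If the regular spins are within $\delta$ of a unit vector, it follows that $|m_B|\ge1/2$.

We prove by induction that $|s_x-u_B|\le\varepsilon_k$, where $\varepsilon_0=2d/L_0$ and $\varepsilon_{k+1}=\varepsilon_k+\Cst\,L_k^{-1/4}$. All $\varepsilon_k$ are at most $\delta/4$. The case $k=0$ holds because there is no steep edge. Now fix a good $(k+1)$-cube $B^*$.

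\smallskip\noindent{\bf (i) Clean cubes.} We claim that the regular spins of a clean cube $B\subset B^*$ of side $\ell$ are within
$$\varepsilon_k+16d\sum_{L_k\le\ell'<\ell}\ell'^{-1/4}\le\delta/3$$
of $u_B$, the sum being over powers of $2$. This is true for $\ell=L_k$. Suppose it holds for $\ell$. Adjacent clean cubes $B,B'$ share a regular vertex, so all their regular spins are within $\delta$ of $u_B$. The pair is not twisted, hence $|m_B\wedge m_{B'}|\le\ell^{-1/4}$. Since $|m_B|,|m_{B'}|\ge1/2$ and $u_B\cdot u_{B'}>0$, we get
\begin{equation}\label{adj}
|u_B-u_{B'}|\le8\ell^{-1/4}.
\end{equation}
If $B^+$ is clean of side $2\ell$, then $m_{B^+}$ is the average of $m_B$ over its subcubes of side $\ell$. So each of them satisfies
\begin{equation}\label{par}
|u_B-u_{B^+}|\le16d\,\ell^{-1/4},
\end{equation}
which proves the claim for $2\ell$.

\smallskip\noindent{\bf (ii) Going around the bad children.} Index the cubes of side $\ell$ in $B^*$ by $d$ integers. At most $n$ of them are not clean. Call a cube \emph{free} if, for every $i$, its $i$-th index is not the $i$-th index of any cube which is not clean.

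Two free cubes are joined by a shortest path of adjacent clean cubes, obtained by changing one index after another. Subcubes of free cubes are free. If $L_{k+1}/\ell>n$, then every cube of side $\ell$ is within $n$ steps, in each direction, of a free one.

Let $B$ be a kept child, and let $\ell_*$ be the largest side with $L_{k+1}/\ell_*>n$. For $L_k\le\ell\le\ell_*$, choose a free cube $B_\ell$ within $n$ steps of the cube of side $\ell$ containing $B$. A shortest path from $B$ to $B_{L_k}$ is clean, because $B$ is kept. By \eqref{adj} and \eqref{par},
$$|u_B-u_{B_{L_k}}|\le\Cst\,L_k^{-1/4},\qquad|u_{B_\ell}-u_{B_{2\ell}}|\le\Cst\,\ell^{-1/4}.$$
Any two free cubes of side $\ell_*$ are at most $2dn$ steps apart. Summing over $\ell$, the vectors $u_B$ of all kept children are within $\Cst\,L_k^{-1/4}$ of each other.

Kept children have $|m_B|\ge1/2$, and the proportion of lost children is at most $1/L_k$. Hence $|u_B-u_{B^*}|\le\Cst\,L_k^{-1/4}$ for every kept child.
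\end{proof}

\section{Inductive argument}\label{sec:ind}
\begin{theorem}\label{thm:ind}
For $0\le k\le K$, the events that the $k$-cubes are bad form a $p_k$-rare family, where $p_k=L_k^{-2dA^2}$.
\end{theorem}
We shall use that the termwise union of $i$ families, each $p$-rare with $p\le 1$, is $ip^{1/i}$-rare. This follows from the pigeonhole principle.

\subsection{Proof of Theorem \ref{thm:ind} in the case $k=0$.}
Confining all spins to a cap of radius $\beta^{-1/2}$ gives $Z\ge(c\beta^{-(N-1)/2})^{|\T|}$. By \eqref{U}, a steep edge has $\beta U\ge c\beta L_0^{-4}\ge c\sqrt\beta$. If every unit cube has a steep edge, there are at least $2^{-d}|\T|$ steep edges. Hence
$$\mathfrak z(\text{a unit cube has a steep edge})\le e^{-c\sqrt\beta}.$$

A tame edge which is not steep has angle difference at most $t_0$. Given the spins, edges which are not steep are therefore rough independently, each with probability at most $|\mathcal P|(1-1/Z_\Psi)\le e^{-c\beta}$.

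It follows that the events that the unit cubes have a rough edge are $e^{-c\sqrt\beta}$-rare. So the bad $0$-cubes are $L_0^de^{-c\sqrt\beta}$-rare, and this number is less than $p_0$. \qed

\subsection{The induction step.}
Assume the statement for $k$. We check that each of the conditions (a), (b), (c) of Definition \ref{def:good} defines an $L_{k+1}^{-dn}$-rare family.

For (a), choose $n$ bad children in each cube. This gives the parameter
$$(L_{k+1}^dp_k)^n\le L_k^{-dA^2n}\le L_{k+1}^{-dn}.$$

For (b), given the spins, the edges satisfy $\max_P|\eta_e^P|>L_k$ independently, with probability at most $e^{-L_k}$. An edge belongs to at most $2^d$ cubes, so we get the parameter $\Cst\,L_{k+1}^d\exp(-2^{-d}L_k)$.

For (c), choose a twisted pair in each of $J$ given cubes. There are at most $2dL_{k+1}^d$ choices per cube. At least $J/(2d\log_2L_{k+1})$ of the chosen pairs have the same side and belong to the same tiling. Proposition \ref{prop:prot} gives the parameter
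$$2dL_{k+1}^d\exp\bigl(-L_k^{1/8}/(2d\log_2L_{k+1})\bigr).$$

The last two parameters are less than $L_{k+1}^{-dn}$, because $L_{k+1}\le L_k^{A^2}$ and $L_0$ is large. Since $n=7A^2$, we have $3L_{k+1}^{-dn/3}\le p_{k+1}$, which concludes the proof. \qed

\subsection{Proof of Theorem \ref{thm:fluct}.}
Suppose first that $|x-y|\le L/4$. By translation invariance we may assume that $x$ and $y$ lie in one $K$-cube $B$. Choose nested $j$-cubes $B_j\subset B$ containing $x$. If $B$ is good and, for each $j<K$, no $j$-cube within $n$ steps of $B_j$ in each direction is bad, then $x$ is regular in $B$. By Theorem \ref{thm:ind} this fails with probability at most $(2n+1)^d\sum_jp_j\le L_0^{-1}$. The same holds for $y$. Lemma \ref{lem:align} now gives
$$\langle|s_x-s_y|^2\rangle\le\Cst\,L_0^{-1/2}\le\Cst\,\beta^{-1/16}.$$
In general, use an intermediate point within $L/4$ of both $x$ and $y$. \qed

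\section{Proof of the protected estimate: Proposition \ref{prop:prot}}\label{sec:prot}
Fix a tiling by $T$ pairs of cubes of side $\ell$. For $v\in\mathcal V$ and $P\in\mathcal P_v$, put $\mu_B=Pm_B\in\mathbb C$, and $Y_t=\operatorname{Im}(\overline{\mu_B}\,\mu_{B'})$ for the pair $t=(B,B')$. Let $\mathcal D$ be the event that
\begin{itemize}
\item all $k$-cubes of $\T$ are good;
\item all their regular spins are within $2\delta$ of $v$;
\item $|Y_t|\ge\kappa\ell^{-1/4}$ for all pairs $t$ of the tiling.
\end{itemize}
By \eqref{wedge}, the chessboard estimate and the subadditivity of $\mathfrak z$, it suffices to prove that for each $v$ and $P$,
\begin{equation}\label{goal}
\Pb(\mathcal D)\le\exp(-T\ell^{1/4}).
\end{equation}
From now on marks and $\eta$ refer to this plane $P$. We take $\theta_x\in(-\pi,\pi]$, measured from the direction of $Pv$. Define the integer forms
$$\nu=(\eta-\nabla\theta)/2\pi,\qquad q=\mathrm d\nu .$$

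\subsection{The defects are sparse}
A \emph{hierarchy} is a sequence $(\I_j)_{0\le j<k}$, where $\I_j$ is a set of $j$-cubes with at most $n'$ members in each $(j+1)$-cube. It \emph{covers} a configuration if every marked edge lies in one of its cubes, and every plaquette $p$ with $q_p\ne0$ meets a cube of $\I_j$ for some $j$ with $|q_p|\le4L_j$. The configuration is \emph{sparse} if some hierarchy covers it. This property depends only on the marked edges and on $(|q_p|)_p$.

On $\mathcal D$, descend from the $k$-cubes through kept children, and let $\I_j$ be the set of lost $j$-cubes encountered. This is a hierarchy. An edge lying in none of its cubes is not rough and has regular endpoints. At these endpoints $r_x\in[r_0,4r_0]$ and $|\theta_x|<\pi/4$. The edge is therefore tame and unmarked, with $\nu_e=0$. On the edges of a cube of $\I_j$ we have $|\eta_e|\le L_j$, since its parent is good, and so $|\nu_e|\le L_j$. Hence this hierarchy covers the configuration.

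Call two plaquettes neighbours if their distance is at most $1$, and call the resulting connected components of the support of $q$ \emph{vortices}. The restriction $q_\gamma$ of $q$ to a vortex $\gamma$ is closed. Let $\Pi_\gamma$ be the $1$-neighbourhood of the smallest box containing $\gamma$.

\begin{lemma}\label{lem:cores}
Suppose that $(\I_j)$ covers the configuration. There is a system of cores of depth $k$, depending only on $(\I_j)$, such that each cube of the hierarchy lies in a core. Moreover, for each vortex $\gamma$ there is $j$ such that $|q_\gamma|\le4L_j$, $\operatorname{diam}\Pi_\gamma\le\Cst\,L_j$, and $\Pi_\gamma$ lies in a core of level at least $j$.
\end{lemma}
\begin{proof}
Let $R\in\{L_j,L_j^{A_2}\}$. Place a ball of radius $2R$ at a corner of each cube of $\I_j$. As long as two of the balls, with radii $\rho\ge\rho'$, are such that $\Delta(z,20\rho)$ meets $\Delta(z',20\rho')$, replace them by $\Delta(z,41\rho)$.

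A ball built from $i$ cubes has radius at most $2\cdot41^{i-1}R$. The first ball with $i>2^dn'$ would have $i\le2^{d+1}n'$, hence diameter less than $L_{j+1}$, and so could not contain more than $2^dn'$ cubes of $\I_j$. Thus no such ball appears. We end with balls of radii in $[R,\Cst\,R]$ whose $20$-fold dilates are disjoint, and the $R$-neighbourhood of each cube lies in one of them.

Call these balls \emph{small} if $R=L_j$ and \emph{large} if $R=L_j^{A_2}$. Each small ball lies in a large ball of the same level, and each large ball contains at most $2^dn'$ of them.

We construct the cores for $j=k-1,\dots,0$. For each large ball $\Delta(z,\rho)$ of level $j$, let $X$ be the union of the small balls of level $j$ in it. If $\Delta(z,20\rho)$ meets a core present before step $j$, add $X$ to one such core. Otherwise $X$ becomes a new core, with level $j$, centre $z$ and radius $\rho$.

At step $i$ a core grows by a distance of at most $L_i^{A_2+1}$, and $\sum_{i<j}L_i^{A_2+1}\le L_j$. So a core of level $j$ stays within $L_j$ of its initial set $X$, which gives (i) in Definition \ref{def:core}. At the end of step $j$ its ball $\Delta(z,20\rho)$ meets no other core, which gives (ii). Property (iii) holds by construction.

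Finally, let $\gamma$ be any connected set of plaquettes, each of which meets a cube of the hierarchy, and let $j$ be the highest level met. We claim that the $1$-neighbourhood of $\gamma$ lies in one small ball of level $j$. Remove the plaquettes meeting $\I_j$. By induction on $j$, the remaining connected pieces have diameter at most $\Cst\,L_{j-1}\le L_j/4$; for $j=0$ nothing remains. So $\gamma$ lies within $L_j/2$ of the cubes of $\I_j$. The claim follows, since distinct small balls of level $j$ are more than $L_j$ apart. A ball is a box, so for a vortex this small ball contains $\Pi_\gamma$.
\end{proof}

\subsection{The conditional law}
We recall the discrete Poincar\'e lemma, as used in \cite{fs}. There is an integer $1$-form $\nu[q_\gamma]$, supported in $\Pi_\gamma$, with
\begin{equation}\label{poinc}
\mathrm d\nu[q_\gamma]=q_\gamma,\qquad\max_e|\nu[q_\gamma]_e|\le\Cst(d)\operatorname{diam}(\Pi_\gamma)\sum_{p\in\gamma}|q_p| .
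\end{equation}
Indeed, the axial gauge gives an integer primitive on $\Pi_\gamma$ bounded by $\sum_{p\in\gamma}|q_p|$. On the boundary of $\Pi_\gamma$ this primitive is closed. That boundary is simply connected since $d\ge3$, so the primitive equals $\nabla\chi$ there, with $\chi$ integer and zero at a corner. Extend $\chi$ by zero inside and subtract $\nabla\chi$. We fix the choice so that $\nu[-q_\gamma]=-\nu[q_\gamma]$.

Call a sparse configuration \emph{unwound} if
$$\nu-\sum_\gamma\nu[q_\gamma]=\nabla\chi\quad\text{for some }\chi\in\Z^\T .$$
Configurations in $\mathcal D$ are unwound. To see this, apply Lemma \ref{lem:cores} to the hierarchy of lost cubes. The form on the left is closed and supported in the cores, which are far apart. So its restriction to each core is closed. That restriction sums to zero along straight loops around the torus which avoid the core, and is therefore a gradient.

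Now condition on $(r_x,s_x^\perp)_x$, on the marked edges, on $(|q_p|)_p$, and on the configuration being sparse and unwound. Choose a covering hierarchy as a function of these data, and take its cores. Put $\varphi=\theta+2\pi\chi$, so that
$$\eta=\nabla\varphi+2\pi\sum_\gamma\nu[q_\gamma].$$
The family $(q_\gamma)_\gamma$ ranges over a product set: each $q_\gamma$ may be any closed form with the prescribed modulus. Each factor is symmetric under a change of sign.

On marked edges set $V_e(t)=\beta t^2/2$. Summing \eqref{cond} over $(q_\gamma)$, we find that $\varphi$, taken modulo constants, has density proportional to
\begin{equation}\label{law}
\prod_ee^{-V_e(\nabla_e\varphi)}\prod_DW_D(\varphi),
\end{equation}
with $W_D$ as in \eqref{W}. Here $\mathcal N_D$ consists of the possible sums $\sum_{\gamma\subset D}\nu[q_\gamma]$. For a core of level $j$, these are bounded by $\Cst\,L_j^{d+2}\le L_j^{d+3}$, by \eqref{poinc} and because the core has at most $\Cst\,L_j^d$ vertices. The variables $Y_t$ are functions of $\varphi$ modulo constants.

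To obtain \eqref{goal}, it now suffices to show that, under \eqref{law},
\begin{equation}\label{goal2}
\Pb\Bigl(\sum_t|Y_t|\ge\kappa\ell^{-1/4}T\Bigr)\le\exp(-T\ell^{1/4}).
\end{equation}

\subsection{Proof of \eqref{goal2}}
Take the cells of Proposition \ref{prop:convex}. Their diameters are at most $R:=\ell^{1/(100d)}$. If $k\ge1$ we also have $\beta\le(2L_0)^8\le R$.

Let $\Omega$ be the set of vertices interior to no cell. The marginal of $\varphi$ on $\Omega$ has density proportional to $e^{-F}$, where $F=\sum_CF_C$ is even and
$$F''\ge\tfrac12\lambda_-\beta\,Q,\qquad Q=\sum_CQ_C .$$
Given $\varphi|_\Omega$, the interiors of the cells are independent. We have $\mu_B=\sum_{x\in B}c_xe^{i\varphi_x}$ with $0\le c_x\le\ell^{-d}$. Put
$$\tilde\mu_B=\E[\mu_B\mid\varphi|_\Omega],\qquad\tilde Y_t=\operatorname{Im}(\overline{\tilde\mu_B}\,\tilde\mu_{B'}),\qquad\epsilon=\kappa\ell^{-1/4}/2 .$$

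\smallskip\noindent{\bf (i) Fluctuations inside the cells.} Since $|\mu_B|\le1$,
$$\sum_t|Y_t-\tilde Y_t|\le\sum_B\bigl(|\operatorname{Re}(\mu_B-\tilde\mu_B)|+|\operatorname{Im}(\mu_B-\tilde\mu_B)|\bigr).$$
The right side is a maximum over $16^T$ choices of signs. For each choice it is a sum over cells of conditionally independent centred variables, bounded by $\Cst\,\ell^{-d}|C^\circ|$. The squares of these bounds add up to at most $\Cst\,T\ell^{-d}R^d$. By Hoeffding's inequality,
\begin{equation}\label{in}
\Pb\Bigl(\sum_t|Y_t-\tilde Y_t|\ge\epsilon T\Bigr)\le16^T\exp(-c\epsilon^2T\ell^dR^{-d}).
\end{equation}

\smallskip\noindent{\bf (ii) A Lipschitz bound.} Let $x\in C^\circ$, $y\in\partial C$ and $H=\sum_{e\in C}V_e(\nabla_e\varphi)$. The weights $W_D$ do not depend on $\varphi_y$. So, for the conditional law in $C$,
$$\Var(\partial_yH)=\E[\partial_y^2H]-\partial_y^2F_C\le2d\lambda_+\beta .$$
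Consequently
$$\bigl|\partial_y\E[e^{i\varphi_x}]\bigr|=\bigl|\operatorname{Cov}(e^{i\varphi_x},\partial_yH)\bigr|\le\Cst\sqrt\beta .$$
It follows that $|\partial_y\tilde Y_t|\le\Cst\,\ell^{-d}R^{d+1}$ for all $y\in\Omega$; this is immediate if $k=0$. The derivative vanishes outside the $R$-neighbourhood $N_t$ of the pair, and its sum over $y$ is zero by rotation invariance.

Let $f\in\R^\Omega$, and let $\tilde f$ be its extension of minimal energy in each cell. The Poincar\'e inequality in the box $N_t$ gives
$$\Bigl|\sum_yf_y\,\partial_y\tilde Y_t\Bigr|^2\le\Cst\,\ell^{2-d}R^{2d+2}\sum_{e\subset N_t}(\nabla_e\tilde f)^2 .$$
The factor $\ell^{2-d}\le\ell^{-1}$ is the order of the effective resistance between the two cubes.

\smallskip\noindent{\bf (iii) Concentration.} Fix signs $\sigma_t$ and let $\Phi=\sum_t\sigma_t\tilde Y_t$. The boxes $N_t$ have bounded overlap, so
$$\Bigl|\sum_yf_y\,\partial_y\Phi\Bigr|^2\le\Cst\,T\ell^{-1}R^{2d+2}\,Q(f).$$
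The function $\Phi$ is odd, and so has mean zero.

If the Hessian of $F$ dominates a positive definite quadratic form, then under $e^{-F}$ a function which is $1$-Lipschitz for that form exceeds its mean by $u$ with probability at most $e^{-u^2/2}$ \cite{led}. We apply this on $\R^\Omega$ modulo constants and sum over the signs:
\begin{equation}\label{out}
\Pb\Bigl(\sum_t|\tilde Y_t|\ge\epsilon T\Bigr)\le2^T\exp(-c\epsilon^2T\ell R^{-2d-2}).
\end{equation}
We have $\epsilon^2\ell R^{-2d-2}\ge c\,\ell^{0.47}$, and $\ell\ge L_0$ is large. So \eqref{in} and \eqref{out} imply \eqref{goal2}. \qed

\section{Proof of Proposition \ref{prop:convex}}\label{sec:conv}
We use the Hardy inequality on $\Z^d$, $d\ge3$ (see \cite{rs}): for finitely supported $f$ and any $x$,
\begin{equation}\label{hardy}
\sum_y\frac{f_y^2}{(1+|y-x|)^2}\le\Cst(d)\sum_e(\nabla_ef)^2 .
\end{equation}
We also use Pr\'ekopa's theorem, that marginals of log-concave functions are log-concave (see \cite{bl}).

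\subsection{The sequence of partitions}
Let $\mathcal C_0$ be the partition into single edges. To obtain $\mathcal C_{j+1}$, merge, for each core of level $j$, all cells of $\mathcal C_j$ having a vertex in $\Delta(z,10\rho)$. By induction:
\begin{itemize}
\item the cells of $\mathcal C_j$ have diameter at most $L_j^{1/(100d)}$;
\item each core of level less than $j$ lies in the interior of a cell of $\mathcal C_j$;
\item each edge touching another core is a cell of $\mathcal C_j$ by itself.
\end{itemize}
Indeed, a new cell lies in $\Delta(z,11\rho)$, so its diameter is at most $L_j^{A_2+1}\le L_{j+1}^{1/(100d)}$. By Definition \ref{def:core} it meets no other new cell and no other core of level at least $j$.

Put $\lambda_j=\lambda_--\sum_{i<j}L_i^{-1}$ and $\Lambda_j=\lambda_+\prod_{i<j}(1+L_i^{-1})$, so that $\lambda_j\ge\lambda_-/2$ and $\Lambda_j\le2\lambda_+$. We prove by induction that, for $C\in\mathcal C_j$, the function $F_C$ is $C^2$ and
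\begin{equation}\label{Hj}
\lambda_j\beta\,Q_C\le F_C''\le\Lambda_j\beta\,Q_C .
\end{equation}
For $j=0$ this is the assumption on $V_e$, and $j=k$ gives the proposition.

Assume \eqref{Hj}, and let $C\in\mathcal C_{j+1}$ be the new cell around a core $D$ of level $j$. We regard $C$ as a subset of $\Z^d$. Let $C'$ range over the cells of $\mathcal C_j$ contained in $C$, and put
$$\Omega=\bigcup_{C'}\partial C',\qquad F=\sum_{C'}F_{C'},\qquad Q=\sum_{C'}Q_{C'} .$$
Write $\Omega$ as a disjoint union $\partial C\cup D\cup\Omega'$. For $f\in\R^\Omega$, let $\tilde f$ be its extension of minimal energy in each $C'$, so that $Q(f)=\sum_{e\in C}(\nabla_e\tilde f)^2$. If $f=0$ on $\partial C$, we extend $\tilde f$ by zero to $\Z^d$.

For $\psi\in\R^{\partial C}$ and $\xi\in\R^D$ define $G$ by
$$e^{-G(\psi,\xi)}=\int_{\R^{\Omega'}}e^{-F(\psi,\xi,\varphi)}\,d\varphi,\qquad\text{so that}\qquad e^{-F_C(\psi)}=\int e^{-G(\psi,\xi)}W_D(\xi)\,d\xi .$$
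The function $F$ has bounded Hessian, and by \eqref{hardy} it is uniformly convex in $(\xi,\varphi)$. The weight $W_D$ grows at most exponentially. So $G$ and $F_C$ are $C^2$, and we may differentiate under the integrals.

Fix $\psi$ and a direction $f\in\R^{\partial C}$. Then
\begin{equation}\label{hess}
\partial_f^2F_C(\psi)=\E\bigl[\partial_f^2G(\psi,\xi)\bigr]-\Var X(\xi),\qquad X(\xi)=\partial_fG(\psi,\xi),
\end{equation}
where $\xi$ has density proportional to $e^{-G(\psi,\xi)}W_D(\xi)$. Since $Q(\varphi)\ge Q_C(\varphi|_{\partial C})$, Pr\'ekopa's theorem gives
\begin{equation}\label{low}
\partial_f^2G\ge\lambda_j\beta\,Q_C(f).
\end{equation}

\subsection{The upper bound}
Let $h$ be the extension of $f$ of minimal energy in $C$. It is harmonic in $\Delta(z,10\rho)$. After subtracting a constant from $f$, which changes neither $\partial_f^2F_C$ nor $Q_C(f)$, we may assume that $h$ has mean zero on that ball. The mean value inequality for harmonic functions \cite{del} and the Poincar\'e inequality give
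$$\max_{\Delta(z,5\rho)}h^2\le\Cst(d)\,\rho^{-d}\sum_{\Delta(z,10\rho)}h^2\le\Cst(d)\,\rho^{-1}Q_C(f).$$

Put $R=L_j^{A_1}$. Let $v$ be zero within distance $R$ of $D$, and equal to $h$ elsewhere. The energy of $h-v$ is at most
$$\Cst(d)\,|D|R^d\rho^{-1}Q_C(f)\le L_j^{-4}Q_C(f),$$
by the choice of $A_2$. Thus the restriction of $v$ to $\Omega$ satisfies
\begin{equation}\label{v}
v=f\text{ on }\partial C,\qquad v=0\text{ on }D,\qquad Q(v)\le(1+L_j^{-1})\,Q_C(f).
\end{equation}

Let $\E_\xi$ denote the expectation for the density proportional to $e^{-F(\psi,\xi,\cdot)}$. Translating the integration variables along $v$, we get
\begin{equation}\label{shift}
X(\xi)=\E_\xi[\partial_vF],\qquad\partial_f^2G\le\E_\xi[\partial_v^2F]\le\Lambda_{j+1}\beta\,Q_C(f).
\end{equation}
With \eqref{hess}, this is the upper bound in \eqref{Hj} at level $j+1$.

\subsection{The core is weakly coupled to the boundary}
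\begin{lemma}\label{lem:lip}
There is $\alpha\in(0,1)$, depending only on $d$ and $\lambda_\pm$, such that for all $x\in D$,
$$|\partial X/\partial\xi_x|^2\le\Cst\,\beta^2(L_j/R)^\alpha\,Q_C(f).$$
\end{lemma}
\begin{proof}
All constants in this proof depend only on $d$ and $\lambda_\pm$. Consider two stationary Langevin processes $\varphi$ and $\varphi'$ on $\Omega'$, with drift $-\partial F$ and the same Brownian motions. Their values on $\partial C\cup D$ are frozen at $(\psi,\xi)$ and $(\psi,\xi+\tau\mathbf 1_x)$ respectively. The difference $w=\varphi'-\varphi$ equals $\tau\mathbf 1_x$ on $\partial C\cup D$, and
$$\dot w_y=-(\mathsf Aw)_y\quad(y\in\Omega'),\qquad\mathsf A=\sum_{C'}\mathsf A_{C'},\qquad\mathsf A_{C'}=\int_0^1F_{C'}''(\varphi+uw)\,du .$$
Each $\mathsf A_{C'}$ satisfies the bounds \eqref{Hj}.

Put $\varrho_y=L_j+|y-x|$ and $g=\varrho^\alpha$. Let $g_{C'}$ be the value of $g$ at some vertex of $C'$, and define
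$$\En=\sum_{C'}g_{C'}Q_{C'}(w).$$
Since $C'$ has diameter at most $L_j$, on $C'$ we have $|g-g_{C'}|\le\Cst\,\alpha g_{C'}$ and $|\nabla g|\le\Cst\,\alpha g_{C'}/\varrho$.

Apply \eqref{hardy} to $\sqrt g\,\tilde w$. This gives
$$\sum_y g_y\tilde w_y^2\varrho_y^{-2}\le\Cst\,\En+\Cst\,\alpha^2\sum_y g_y\tilde w_y^2\varrho_y^{-2},$$
so for small $\alpha$ the left side is at most $\Cst\,\En$. Using $(g-g_{C'})\tilde w$ as a trial extension in each cell, we deduce
$$\sum_{C'}g_{C'}^{-1}\,Q_{C'}\bigl((g-g_{C'})w\bigr)\le\Cst\,\alpha^2\En .$$
By the Cauchy--Schwarz inequality,
\begin{align*}
(gw)\cdot\mathsf Aw&=\sum_{C'}g_{C'}\,w\cdot\mathsf A_{C'}w+\sum_{C'}\bigl((g-g_{C'})w\bigr)\cdot\mathsf A_{C'}w\\
&\ge\beta(\lambda_-/2-\Cst\,\alpha)\,\En .
\end{align*}
We fix $\alpha$ so that the last bracket is at least $\lambda_-/4$.

The edges at $x$ are cells of $\mathcal C_j$, so $|(\mathsf Aw)_x|\le\Cst\,\beta\sqrt{\En/g_x}$. Therefore
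$$\frac{d}{dt}\,\frac12\sum_{y\in\Omega'}g_yw_y^2=-(gw)\cdot\mathsf Aw+g_x\tau(\mathsf Aw)_x\le-c\beta\En+\Cst\,\beta L_j^\alpha\tau^2 .$$
Taking expectations and integrating over a long time, we obtain $\inf_t\E[\En(t)]\le\Cst\,L_j^\alpha\tau^2$.

By \eqref{shift} and stationarity, $X(\xi+\tau\mathbf 1_x)-X(\xi)=\E[v\cdot\mathsf Aw]$ at every time. A cell on which $v$ does not vanish identically has $g_{C'}\ge cR^\alpha$. Hence
$$|v\cdot\mathsf Aw|^2\le\Cst\,\beta^2\,Q(v)\,R^{-\alpha}\En .$$
The lemma follows from \eqref{v} on letting $\tau\to0$.
\end{proof}

\subsection{The fluctuations of the core are bounded}
\begin{lemma}\label{lem:var}
There is $\xi^*=\xi^*(\psi)\in\R^D$ such that, for the law in \eqref{hess},
$$\E|\xi-\xi^*|^2\le\Cst\,L_j^{7d+11}.$$
\end{lemma}
\begin{proof}
By \eqref{hardy}, a function equal to $0$ on $\partial C$ and to $\xi$ on $D$ has energy at least $c\max_x\xi_x^2$. Its energy is at most $4d|\xi|^2$ if it vanishes elsewhere. As in \eqref{low} and \eqref{shift}, the Hessian of $G$ in $\xi$ therefore lies between $c\beta|D|^{-1}$ and $\Cst\,\beta$.

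Let $\mathcal K\subset\R^D$ be the space of functions with zero gradient on every edge of $D$ whose weight is singular. Let $\xi^*$ minimise $G(\psi,\cdot)$ on $\mathcal K$. Write $\xi=\zeta+\xi'$ with $\xi'\in\mathcal K$ and $\zeta\perp\mathcal K$. Regard \eqref{W} as a mixture over $\nu$, and condition on $\nu$ and $\zeta$.

On singular edges $|\nabla_e\zeta|\le\Cst\,L_j^{d+3}$, and $\zeta$ has mean zero on each cluster of such edges. So $|\zeta|\le\Cst\,|D|^{3/2}L_j^{d+3}$.

The singular factors do not depend on $\xi'$. The conditional density of $\xi'$ is thus proportional to $e^{-\Gamma}$, where
$$\Gamma(\xi')=G(\psi,\xi)+\sum_{\substack{e\subset D\\ \text{non-singular}}}\bigl(V_e(\nabla_e\xi+2\pi\nu_e)-V_e(\nabla_e\xi)\bigr).$$
The gradient of the last sum has norm at most $\Cst\,\beta|D|^{1/2}L_j^{d+3}$. It follows that
$$(\xi'-\xi^*)\cdot\partial\Gamma(\xi')\ge c\beta|D|^{-1}|\xi'-\xi^*|^2-\Cst\,\beta|D|^{3/2}L_j^{d+3}\,|\xi'-\xi^*| .$$
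By integration by parts, the conditional mean of the left side is $\dim\mathcal K\le|D|$. Hence $\E|\xi'-\xi^*|^2\le\Cst\,|D|^5L_j^{2d+6}$. We conclude with the bound on $\zeta$ and $|D|\le L_j^{d+1}$.
\end{proof}

\subsection{The lower bound}
We combine Lemmas \ref{lem:lip} and \ref{lem:var}, and use $\beta\le(2L_j)^8$:
$$\Var X\le\Cst\,|D|\,\beta^2\,(L_j/R)^\alpha L_j^{7d+11}\,Q_C(f)\le\Cst\,L_j^{8d+20-\alpha(A_1-1)}\,\beta\,Q_C(f).$$
By the choice of $A_1$ this is at most $L_j^{-1}\beta\,Q_C(f)$. Then \eqref{hess} and \eqref{low} give $\partial_f^2F_C\ge\lambda_{j+1}\beta\,Q_C(f)$. This completes the induction, and the proof of Proposition \ref{prop:convex}. \qed

\end{document}
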